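\documentclass[11pt,twoside]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\Pb{\mathbb{P}}
\def\En{\mathsf{H}}
\def\In{\mathsf{I}}
\def\G{\Gamma}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\SL{{\rm SL}}
\def\Cay{{\rm Cay}}
\def\TV{{\rm TV}}
\def\bX{\mathbf{X}}
\def\bY{\mathbf{Y}}
\def\bZ{\mathbf{Z}}
\def\bW{\mathbf{W}}
\def\bV{\mathbf{V}}
\def\bF{\mathbf{F}}

\title{On lossless flattening for multiplicatively invariant sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it\small
Let $A\subseteq\F_p$ be invariant, or almost invariant, under multiplication by a single element whose order is slightly larger than $\log p$. We prove that $|A+B|\ge(|A||B|)^{1-\eps}$ for every set $B$, provided $|A|\le p^{1/(\log\log p)^{C}}$. The proof gives an entropy flattening lemma with the optimal exponent, and it uses neither girth bounds nor incidence theorems. Applications are given to additive shifts of multiplicative subgroups and to growth in $\SL_2(\F_p)$.
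}

\section{Introduction}

Let $p$ be a prime number and let $\G\le\F_p^*$ be a multiplicative subgroup. Once $|\G|$ is much larger than $\log p$, there may be short additive relations between the elements of $\G$ which do not come from characteristic zero. So the graph $\Cay(\F_p,\G)$ has no useful girth property. Nevertheless, one expects that small subgroups grow almost freely, that is, $|\G+\G|\ge|\G|^{2-\eps}$; see, e.g., \cite{CCS}. Stepanov's method gives the exponent $3/2$, see \cite{HBK}, and Shkredov and Vyugin \cite{SV} proved

\begin{theorem}\label{t:SV}
If $1<|\G|\ll\sqrt p$, then $|\G+\G|\gg|\G|^{5/3}\log^{-1/2}|\G|$.
\end{theorem}

The iterated sumsets of $\G$ are not subgroups, but they are $\G$--invariant. Thus for further growth one needs the same information about an arbitrary $\G$--invariant set $A$, and here much less is known. Even the sharp incidence theorem of Lewko \cite{L} leads only to $|A+A|\gg|A||\G|^{1/2}$ for small $A$, which says little if $|\G|$ is much smaller than $|A|$.

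A loss of a similar nature occurs in the Bourgain--Gamburd machine \cite{BG}, and in its girth--free variant due to Shkredov \cite{S}, who applied the machine to additive shifts of multiplicative subgroups. One convolution multiplies the entropy of a measure by $1+c$ for a small $c>0$, whereas the largest conceivable factor is $2$. We show that in the additive group of $\F_p$ a very small amount of multiplicative symmetry already forces the factor $2-\eps$. Below $\varphi$ is the Euler function and $r_{A+B}(x)$ is the number of pairs $(a,b)\in A\times B$ with $a+b=x$.

\begin{theorem}\label{t:main}
For every $\eps\in(0,1)$ there is $C=C(\eps)$ such that the following holds for all primes $p\ge C$. Let $\lambda\in\F_p^*$ have multiplicative order $t$, and let $A\subseteq\F_p$ be a non--empty set with
\begin{equation}\label{cond:main}
|A\cap\lambda A|\ge\left(1-2^{-(\log\log p)^4}\right)|A|\,,
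\qquad
\log|A|\le\frac{\min\{\varphi(t),\log p\}}{(\log\log p)^{C}}\,.
\end{equation}
Then for any non--empty set $B\subseteq\F_p$ one has
\begin{equation}\label{f:main}
|A+B|\ge(|A||B|)^{1-\eps}\,.
\end{equation}
Moreover, $r_{A+B}(a+b)\le(|A||B|)^{\eps}$ for all but at most $\eps|A||B|$ pairs $(a,b)\in A\times B$.
\end{theorem}

The main point is that the gain in \eqref{f:main} is measured by the size of $A$ and not by the size of its group of symmetries. For example, a group of order $\log^2p$ is enough to give $|A+A|\ge|A|^{2-\eps}$ for invariant sets of size $\exp(\log^{0.99}p)$. The restriction in terms of $\varphi(t)$ is necessary up to a power of $\log\log p$, see Remark \ref{r:sharp}. Taking $A=\G$, we obtain the expected exponent in Theorem \ref{t:SV} for small subgroups.

\begin{corollary}\label{c:shifts}
Let $\eps\in(0,1)$, let $C=C(\eps)$ be sufficiently large, $p\ge C$, and let $\G\le\F_p^*$ satisfy $\log p\le|\G|\le p^{1/(\log\log p)^C}$. Then $|\G+\G|\ge|\G|^{2-\eps}$, and for all but at most $\eps|\G|^2$ pairs $(x,y)\in\G^2$ one has
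\[
|\G\cap(\G+x-y)|\le|\G|^{\eps}\,.
\]
\end{corollary}

If the multiplier is a fixed integer, then the factors $\log\log p$ can be removed.

\begin{theorem}\label{t:integer}
For every integer $b\ge2$ and every $\eps\in(0,1)$ there is $c>0$ such that the conclusions of Theorem \ref{t:main} hold for all primes $p\nmid b$ and all non--empty sets $A\subseteq\F_p$ which are invariant under $x\mapsto bx$ and satisfy $|A|\le p^{c}$.
\end{theorem}

Since invariance is inherited by sumsets, our flattening can be iterated. This gives almost optimal growth in $\SL_2(\F_p)$ for generating sets of the kind studied in \cite{S}, namely, a set of translations together with one non--linear map $g$. There is no dependence on $g$, and the translations are not confined to a short interval. Write $u_s$ for the matrix of the map $x\mapsto x+s$ and $\mathbf{B}$ for the group of upper triangular matrices.

\begin{corollary}\label{c:growth}
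Let $\eps\in(0,1)$, let $C=C(\eps)$ be sufficiently large, and $p\ge C$. Let $\G\le\F_p^*$, $\varphi(|\G|)\ge\log p$, and let $A\subseteq\F_p$ be a $\G$--invariant set, $|A|\ge2$. Then for all $k\ge1$ the $k$--fold sumset of $A$ satisfies
\begin{equation}\label{f:kA}
\log|A+\dots+A|\ge\min\left\{(k/2)^{1-\eps}\log|A|\,,\ \frac{\log p}{(\log\log p)^C}\right\}.
\end{equation}
Further, for every $g\in\SL_2(\F_p)\setminus\mathbf{B}$ the Cayley graph of $\SL_2(\F_p)$ with the generators $g^{\pm1}$ and $u_{\pm a}$, $a\in A$, has diameter at most
\begin{equation}\label{f:diam}
\left(\frac{\log p}{\log|A|}\right)^{1+\eps}(\log\log p)^{C}\,.
\end{equation}
\end{corollary}

By counting, the diameter is always $\gg\log p/\log|A|$.

Let us describe the proof. Following Gowers, Green, Manners and Tao \cite{GGMT}, we repeatedly replace a random variable either by the sum of two independent copies or by a fibre of this sum. These are also the two operations of Ar{\i}kan's polarization \cite{A}, and they preserve multiplicative invariance. The last step of the argument of \cite{GGMT} uses torsion. Our main new ingredient, Proposition \ref{p:main}, replaces torsion by approximate invariance under multiplication by an integer. Such invariance can be created artificially, in the spirit of the construction of Konyagin and {\L}aba \cite{KL}. As a result, any loss in \eqref{f:main} produces an almost $\lambda$--invariant random variable whose sums of $(\log p)^{O(1)}$ copies hardly grow. This is excluded by an argument of Konyagin \cite{K}, which we adapt in the Appendix. Theorem \ref{t:integer} can be compared with the results of Lindenstrauss, Meiri and Peres \cite{LMP} on convolutions of invariant measures on the circle.

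We stress what is not proved here. For a general multiplier we do not reach sets of size $p^c$. Corollary \ref{c:shifts} concerns typical shifts from $\G-\G$, and it gives no new bound for the worst shift or for the additive energy. Finally, Corollary \ref{c:growth} does not give uniform expansion for bounded generating sets, which is known for almost all primes \cite{BB}.

\section{Definitions}\label{sec:def}

Logarithms are taken to base $2$, and $\ll$, $\gg$ are the Vinogradov symbols. We put $x_+=\max\{x,0\}$. All random variables take finitely many values. We write $\En$ for the Shannon entropy, $\In$ for the mutual information, and $\TV(X,Y)$ for the total variation distance between the laws of $X$ and $Y$.

A {\it source} is a pair of random variables $\bX=(X,T)$, where $X\in\F_p$ and $T$ is arbitrary. We call $T$ the side information and put $\En(\bX)=\En(X|T)$. A random variable is regarded as a source with constant side information. For $c\in\F_p^*$ put $c\bX=(cX,T)$. The sum of the sources $\bX=(X,T)$ and $\bY=(Y,U)$ is $\bX+\bY=(X+Y,(T,U))$, and it is always formed from independent copies. The sum of $n$ copies of $\bX$ is denoted by $\bX^{(n)}$. We have
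\[
\max\{\En(\bX),\En(\bY)\}\le\En(\bX+\bY)\le\En(\bX)+\En(\bY)\,,
\]
as well as the Kaimanovich--Vershik inequality \cite{KV}
\begin{equation}\label{f:KV}
\En(\bX+\bY+\bZ)-\En(\bY+\bZ)\le\En(\bX+\bY)-\En(\bY)\,.
\end{equation}
In particular, the function $n\mapsto\En(\bX^{(n)})$ is non--decreasing and concave.

Having two independent copies $(X,T)$, $(X',T')$ of $\bX$, define the {\it sum} and the {\it fibre}
\[
\bX^+=(X+X',\,(T,T'))\,,\qquad \bX^-=(X,\,(T,T',X+X'))\,.
\]
Put $d(\bX)=\En(\bX^+)-\En(\bX)$. If $\En(\bX)>0$, then put $\rho(\bX)=d(\bX)/\En(\bX)\in[0,1]$. By the chain rule,
\[
\En(\bX^\pm)=\En(\bX)\pm d(\bX)\,.
\]
For any sources $\bX_1,\dots,\bX_n$ one has the fibring inequality (cf. \cite{GGMT})
\begin{equation}\label{f:fibring}
\En(\bX_1^++\dots+\bX_n^+)+\En(\bX_1^-+\dots+\bX_n^-)\le2\En(\bX_1+\dots+\bX_n)\,.
\end{equation}
Indeed, let $S=\sum X_i$ and $S'=\sum X'_i$ be two independent copies of the sum, and condition on all side information. The right--hand side equals $\En(S+S')+\En(S|S+S')$, and the last term can only decrease when all the sums $X_i+X_i'$ are revealed.

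For a word $w$ of length $|w|$ in the letters $\pm$, let $\bX^w$ be obtained from $\bX$ by performing the operations from left to right. We identify the letters with $\pm1$. If $w$ is uniformly distributed among the words of a given length, then by induction
\begin{equation}\label{f:mart}
\E\,\En(\bX^w)=\En(\bX)\,,\qquad \E\,d(\bX^w)\le d(\bX)\,,\qquad \E\,\En(\bX^w+\bY^w)\le\En(\bX+\bY)\,.
\end{equation}

Finally, let $b\ge2$ be an integer, $p\nmid b$. We say that $\bX$ is {\it $\sigma$--stable} with respect to $b$ if for every word $w$ and every source $\bZ$
\begin{equation}\label{def:stable}
\En(b\bX^w+\bZ)\le\En(\bX^w+\bZ)+2^{|w|}\sigma\,.
\end{equation}
In this case $\bX^w$ is $2^{|w|}\sigma$--stable. A random variable $X$ having the same law as $bX$ is $0$--stable. Dilations preserve entropy, so $in$ applications of \eqref{def:stable} with the empty word give
\begin{equation}\label{f:stable_powers}
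\En(b^i\bX^{(n)}+\bZ)\le\En(\bX^{(n)}+\bZ)+in\sigma\,.
\end{equation}

\section{On sums and fibres}\label{sec:fibres}

We start with two lemmas which hold for arbitrary sources. The first one compares the sums and fibres of $\bX$ with a source $\bW$ of small doubling.

\begin{lemma}\label{l:compare}
Let $\bX$, $\bW$ be sources and let $w$ be a uniformly distributed word of length $N$. Then
\[
\E\big(\En(\bX^w)-\En(\bW)\big)_+\le\En(\bX+\bW)-\En(\bW)+Nd(\bW)\,.
\]
\end{lemma}
\begin{proof}
We have
\[
\big(\En(\bX^w)-\En(\bW)\big)_+\le\big(\En(\bX^w+\bW^w)-\En(\bW^w)\big)+|\En(\bW^w)-\En(\bW)|\,.
\]
By \eqref{f:mart} the mean of the first term is at most $\En(\bX+\bW)-\En(\bW)$. The second term does not exceed the sum of $d(\bW^u)$ over the $N$ proper prefixes $u$ of $w$, and it remains to use \eqref{f:mart} again.
\end{proof}

The second lemma transfers a bound for $\rho$ from sums of two copies to sums of many copies.

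\begin{lemma}\label{l:long}
Let $\bX$ be a source, $\En(\bX)>0$, $\rho=\rho(\bX)$. Let $I,s\ge1$ be integers and $\delta\in(0,1)$. Then there is a word $w$, $|w|<s$, such that $\bY=\bX^w$ satisfies
\[
\left|\log\frac{\En(\bY)}{\En(\bX)}\right|\le\frac{3s\rho}{\delta}\,,
\qquad
\En(\bY^{(2^I)})\le\left(1+\frac{\rho+\sqrt{2I/s}}{1-\delta}\right)^{I}\En(\bY)\,.
\]
\end{lemma}
\begin{proof}
Consider the Markov chain which starts at $\bX$ and passes from $\bY$ to $\bY^\pm$ with probability $(1\pm\rho(\bY))/2$. It never visits a source of zero entropy. For the current state $\bY$ and $0\le i<I$ put
\[
\rho_i=\rho(\bY^{(2^i)})\,,\qquad \Phi_i=\log\frac{\En(\bY^{(2^i)})}{\En(\bY)}\in[0,i]\,.
\]
The mean of $\rho_0$ after one step is $(d(\bY^+)+d(\bY^-))/(2\En(\bY))\le\rho_0$. Hence $\E\rho_0\le\rho$ at all times. Also, in one step $\log\En(\bY)$ changes by at most $3\rho_0$ in mean absolute value.

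By \eqref{f:fibring}, we have $\En((\bY^\pm)^{(2^i)})\le(1\pm\rho_i)\En(\bY^{(2^i)})$, with equality for the sign $+$. Thus the mean increment of $\Phi_i$ in one step is at most
\[
\sum_\pm\frac{1\pm\rho_0}{2}\log\frac{1\pm\rho_i}{1\pm\rho_0}\le-\frac{(\rho_i-\rho_0)^2}{2}\,,
\]
where we have used Pinsker's inequality.

Stop the chain at an independent time, uniformly distributed in $\{0,\dots,s-1\}$. Since $0\le\Phi_i\le I$, the stopped state satisfies $\E(\rho_i-\rho_0)^2\le2I/s$. Putting $\bar\rho=I^{-1}\sum_{i<I}\rho_i$, we get
\[
\E\bar\rho\le\rho+\sqrt{2I/s}\,,\qquad \E\left|\log\frac{\En(\bY)}{\En(\bX)}\right|\le3s\rho\,.
\]
So the first inequality of the lemma holds with probability at least $1-\delta$, and this event contains an outcome with $\bar\rho\le(1-\delta)^{-1}\E\bar\rho$. It remains to note that
\[
\En(\bY^{(2^I)})/\En(\bY)=\prod_{i<I}(1+\rho_i)\le(1+\bar\rho)^I\,.\qedhere
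\]
\end{proof}

Now we come to the main result of this Section. It says that for a stable source the ratio $\rho$ can always be decreased, unless it equals zero or is close to one.

\begin{proposition}\label{p:main}
Let $b\ge2$ be an integer and $\eta\in(0,1)$. There are $n\ge1$ and $\kappa\in(0,1)$, depending only on $b$ and $\eta$, with the following property. Let $\bX$ be a source with $0<\rho(\bX)\le1-\eta$ which is $\kappa d(\bX)$--stable with respect to $b$. Then there is a word $w$, $|w|\le n$, such that
\[
\rho(\bX^w)\le(1-\kappa)\rho(\bX)\,,\qquad
\left|\log\frac{\En(\bX^w)}{\En(\bX)}\right|\ll_{b,\eta}\rho(\bX)\,.
\]
\end{proposition}
\begin{proof}
Write $H$, $d$, $\rho$ for $\En(\bX)$, $d(\bX)$, $\rho(\bX)$, and put $\Pi_w=\prod_i(1+w_i\rho)$.

\smallskip
{\it Step 1. Reduction to rigid sources.}
Call $\bX$ {\it $(l,\kappa)$--rigid} if
\begin{equation}\label{def:rigid}
d(\bX^w)\ge(1-\kappa)\rho\,\En(\bX^w)\qquad\mbox{for all }|w|\le l\,.
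\end{equation}
By \eqref{f:mart}, the differences between the two sides of \eqref{def:rigid} sum to at most $2^k\kappa d$ over the words of length $k$. For a rigid source they are non--negative, and hence $|d(\bX^w)-\rho\En(\bX^w)|\le2^{|w|}\kappa d$ for $|w|\le l$. By induction on the length we derive
\begin{equation}\label{f:rigid}
|\En(\bX^w)-\Pi_wH|\le4^{|w|}\kappa d\qquad\mbox{for all }|w|\le l+1\,.
\end{equation}

It is enough to find $n$ and $\kappa$ such that no source satisfying our assumptions is $(n,\kappa)$--rigid. Indeed, this remains true for smaller $\kappa$, so we can suppose that $\kappa\le(\eta/4)^n/2$. Take a shortest word $w$ which violates \eqref{def:rigid}. It is non--empty and \eqref{f:rigid} holds for it. Since $\Pi_w\ge\eta^n$, the ratio $\En(\bX^w)/(\Pi_wH)$ differs from one by at most $\rho/2$, and $w$ has the required properties.

Suppose that there are no such $n$ and $\kappa$. Then for every $\nu$ there is a source (over some $\F_p$, $p\nmid b$) with $0<\rho\le1-\eta$ which is $(\nu,1/\nu)$--rigid and $d/\nu$--stable. Passing to a subsequence, we can assume that $\rho\to\rho_\infty\in[0,1-\eta]$. Below $o(\cdot)$ refers to $\nu\to\infty$, all other parameters being fixed. By \eqref{f:rigid}, for each fixed word
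\begin{equation}\label{f:asymp}
\En(\bX^w)=\Pi_wH+o(d)\,.
\end{equation}

{\it Step 2. Almost independent half--sums.}
Let $K$ be a large integer, $j=2^K$, $J=2^j$. Take independent copies $(X_v,T_v)$ of $\bX$, indexed by $v\in\{0,1\}^j$, and put
\[
\Omega=\Big((T_v)_v\,,\ \sum_vX_v\Big)\,,\qquad A_i=\sum_{v:\,v_i=0}X_v\,,\quad i=1,\dots,j\,.
\]
Let $w(i)$ be the word of length $j$ with the letter $-$ in position $i$ and $+$ elsewhere. Each pair $(A_i,\Omega)$ is a copy of the source $\bF=\bX^{w(j)}$. Its entropy is
\[
F:=\En(\bF)=(1+\rho)^{j-1}(1-\rho)H+o(d)\,.
\]
For each $u\in\{0,1\}^{j-i}$ reveal the sum of $X_v$ over all $v$ with $(v_{i+1},\dots,v_j)=u$, and reveal all $T_v$. These data determine $\Omega,A_{i+1},\dots,A_j$. With this side information $A_i$ becomes a copy of $\bX^{w(i)}$. Hence \eqref{f:asymp} gives
\begin{equation}\label{f:indep}
\En(A_i\,|\,\Omega,A_{i+1},\dots,A_j)\ge F-o(d)\,.
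\end{equation}
Thus $\En(A_1,\dots,A_j|\Omega)\ge\sum_i\En(A_i|\Omega)-o(d)$. In particular, given $\Omega$, any two disjoint subfamilies of $A_1,\dots,A_j$ have mutual information $o(d)$.

\smallskip
{\it Step 3. Sums of the half--sums grow slowly.}
For $0\le l\le K$ put $B_l=A_1+\dots+A_{2^l}$ and $h_l=\En(B_l|\Omega)$, so $h_0=F$. The coefficient of each $X_v$ in $B_l$ is an integer from $[0,2^K]$. Let $M$ be the least power of two with $M\ge b(K+1)$. Expanding the coefficients in base $b$, we write $B_l=R_1+\dots+R_M$. Here each $R_m$ has the form $b^i\sum_{v\in V}X_v$ for some $i\le K$ and some (possibly empty) set $V\subseteq\{0,1\}^j$.

Let $s\ge2$ be a power of two. Take new independent copies $Z_1,\dots,Z_M$ of $\bX^{(sJ)}$ and put $Z=\sum_mZ_m$. Conditioning only on the side information of the copies of $\bX$ involved, we have by the data processing inequality
\begin{align*}
\En(B_l+Z)-\En(Z)&=\In(B_l;B_l+Z)\le\In\big((R_m)_m;(R_m+Z_m)_m\big)\\
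&\le\sum_{m}\big(\En(R_m+Z_m)-\En(Z_m)\big)\,.
\end{align*}
By \eqref{f:stable_powers} and concavity, each term of the last sum is at most
\[
\En(\bX^{(sJ+J)})-\En(\bX^{(sJ)})+o(d)\le\frac2s\left(\En(\bX^{(sJ)})-\En(\bX^{(sJ/2)})\right)+o(d)\,.
\]
Put $\theta=\log(1+\rho)$. By \eqref{f:asymp} one has $\En(\bX^{(k)})=k^\theta H+o(d)$ for every fixed power of two $k$. Since $h_l\le\En(B_l+Z)$, we conclude that
\begin{equation}\label{f:q}
h_l\le qF+o(d)\,,\qquad\mbox{where}\quad q=\frac{1+\rho}{1-\rho}\left((Ms)^\theta+2\rho Ms^{\theta-1}\right).
\end{equation}

{\it Step 4. Random variables of small doubling.}
Put $\tau=(q-1)F/K$. By \eqref{f:q} there is $l<K$ with $h_{l+1}-h_l\le\tau+o(d)$. Let $B=B_l$, $\Sigma=B_{l+1}$ and $B'=\Sigma-B$. By symmetry $\En(B'|\Omega)=h_l$, and by Step 2 we have $\In(B;B'|\Omega)=o(d)$. Therefore
\begin{equation}\label{f:info}
\In(B;\Sigma\,|\,\Omega)=h_{l+1}-h_l+o(d)\le\tau+o(d)\,.
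\end{equation}
For a value $\omega$ of the pair $(\Omega,\Sigma)$ let $W_\omega$ be $B$ conditioned on this value. We claim that, on average over $\omega$,
\begin{align}
\E\,\En(W_\omega)&\le qF+o(d)\,,\label{f:W1}\\
\E\,d(W_\omega)&\le4\tau+o(d)\,,\label{f:W2}\\
\E\big(\En(\bF+W_\omega)-\En(W_\omega)\big)&\le\rho F+\tau+o(d)\,.\label{f:W3}
\end{align}
Bound \eqref{f:W1} follows from \eqref{f:q}.

Bound \eqref{f:W2} is a form of the entropy Balog--Szemer\'edi--Gowers lemma \cite{T}, \cite{GGMT}. Take two copies $(C_1,C_1')$, $(C_2,C_2')$ of $(B,B')$, conditionally independent given $(\Omega,\Sigma)$. Then $D=C_1-C_2=C_2'-C_1'$ is a function of $(C_1,C_2)$ and also of $(C_1',C_2')$. By submodularity,
\[
\En(D|\Omega)\le4h_l-\En(C_1,C_1',C_2,C_2'\,|\,\Omega)=4h_l-2\En(B,B'|\Omega)+h_{l+1}=h_{l+1}+o(d)\,.
\]
Together with \eqref{f:info} this gives $\En(D|\Omega,\Sigma)-\En(B|\Omega,\Sigma)\le2\tau+o(d)$. On the other hand, for independent copies $W_1,W_2,W_3$ of any random variable $W$, inequality \eqref{f:KV} implies
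\[
d(W)\le\En(W_1+W_2-W_3)-\En(W)\le2\big(\En(W_1-W_2)-\En(W)\big)\,,
\]
and \eqref{f:W2} follows.

To get \eqref{f:W3}, take a copy $(Y,U)$ of $\bF$ independent of everything else. By \eqref{f:info}, the left--hand side of \eqref{f:W3} exceeds the quantity
\[
\En(Y+B\,|\,U,\Omega)-\En(B|\Omega)=\In(Y;Y+B\,|\,U,\Omega)
\]
by at most $\tau+o(d)$. Using the independence of $(Y,U)$, and then \eqref{f:indep} and \eqref{f:asymp}, we see that this quantity is at most
\[
\In(Y;Y+A_1\,|\,U,\Omega,A_2,\dots,A_j)\le\En(\bF+\bF)-F+o(d)=\rho F+o(d)\,.
\]
The claim is proved.

\smallskip
{\it Step 5. The contradiction.}
Apply Lemma \ref{l:compare} to $\bF$ and $W_\omega$ and average over $\omega$, using the convexity of $x\mapsto x_+$. By \eqref{f:asymp} we have $\En(\bF^w)=\Pi_wF+o(d)$. Substituting \eqref{f:W1}--\eqref{f:W3} and dividing by $F\gg_\eta H$, we obtain for every fixed $N$
\begin{equation}\label{f:final}
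\E(\Pi_w-q)_+\le\rho+\frac{(4N+1)(q-1)}{K}+o(\rho)\,,
\end{equation}
where $w$ is a uniformly distributed word of length $N$. It remains to choose $K$, $s$ and $N$. Recall that $M\ll_bK$.

Suppose first that $\rho_\infty=0$. Take $s=M$ and $N=\lfloor\sqrt K\rfloor$. Then $q=1+a\rho+o(\rho)$ with $a=2\log M+4$, and $\Pi_w=1+\rho\sum_iw_i+o(\rho)$. Dividing \eqref{f:final} by $\rho$ and passing to the limit, we get
\[
\E(w_1+\dots+w_N-a)_+\le1+(4N+1)a/K\,.
\]
For large $K$ the left--hand side is $\gg K^{1/4}$ and the right--hand side is at most $2$. This is a contradiction.

Now let $\rho_\infty>0$. Passing to the limit, we have \eqref{f:final} with $\rho=\rho_\infty$ and without the error term. Here $0<\theta<1$. Put $c=(1-\theta)^2$, take $s$ of order $M^{1-\theta}$, and $N=\lfloor K^{c/2}\rfloor$. Then $q\ll_{b,\eta}K^{1-c}$, so the right--hand side of \eqref{f:final} tends to $\rho<1$ as $K\to\infty$. But $\E\,\Pi_w=1$, and hence the left--hand side equals
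\[
1-\E\min\{\Pi_w,q\}\ge1-\sqrt q\left(\frac{\sqrt{1+\rho}+\sqrt{1-\rho}}{2}\right)^N,
\]
which tends to one. Again we have a contradiction, and the proposition is proved.
\end{proof}

\begin{corollary}\label{c:iterate}
For every integer $b\ge2$ and $\eta\in(0,1)$ there is $C_*=C_*(b,\eta)$ with the following property. Let $0<\rho_*\le1/2$, and let $\bX$ be a source with $\En(\bX)>0$ and $\rho(\bX)\le1-\eta$ which is $\rho_*^{C_*}\En(\bX)$--stable with respect to $b$. Then there is a word $w$ such that
\[
|w|\le C_*\log(1/\rho_*)\,,\qquad\rho(\bX^w)\le\rho_*\,,\qquad C_*^{-1}\le\En(\bX^w)/\En(\bX)\le C_*\,.
\]
\end{corollary}
\begin{proof}
We apply Proposition \ref{p:main} repeatedly while the ratio $\rho$ exceeds $\rho_*$. After $i$ applications the ratio is at most $(1-\kappa)^i$. Hence there are $O_{b,\eta}(\log(1/\rho_*))$ applications, and in total the logarithm of the entropy changes by $O_{b,\eta}(1)$. Before each application the current source therefore has $d\gg_{b,\eta}\rho_*\En(\bX)$, and it is $\rho_*^{C_*-O_{b,\eta}(1)}\En(\bX)$--stable. If $C_*$ is large enough, then the assumptions of the proposition hold at every step.
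\end{proof}

\section{The flattening theorem}\label{sec:flat}

An almost $\lambda$--invariant random variable need not be stable with respect to any small integer. The next lemma shows how to produce stability.

\begin{lemma}\label{l:closure}
Let $p$ be odd, $\bV$ be a source and $K\ge1$. Then $\bW=\bV+2\bV+\dots+2^{K-1}\bV$ is $\En(\bW)/K$--stable with respect to $2$.
\end{lemma}
\begin{proof}
Let $\bW_k$ be the analogous sum of $k$ terms and $f(k)=\En(\bW_k)$, $f(0)=0$. Since $\bW_k=\bV+2\bW_{k-1}$, inequality \eqref{f:KV} gives
\[
f(k+1)-f(k)\le\En(2^k\bV+2\bW_{k-1})-\En(2\bW_{k-1})=f(k)-f(k-1)\,.
\]
Thus $f$ is concave, and $\bY=\bW_{K+1}$ satisfies $\En(\bY)-\En(\bW)\le\En(\bW)/K$.

The source $\bY^w$ is built from $2^{|w|}$ independent copies $Y_v$ of $\bY$ by means of linear forms. Using $\bY=\bW+2^K\bV$, write $Y_v=W_v+E_v$. If we reveal all $E_v$, then $\bY^w$ turns into $\bW^w$ up to a known shift. Hence $\En(\bY^w+\bZ)$ drops to $\En(\bW^w+\bZ)$. The drop is at most the mutual information between $(Y_v)_v$ and $(E_v)_v$, given the side information of these copies, and this equals $2^{|w|}(\En(\bY)-\En(\bW))$. The same revealing with the decomposition $\bY=2\bW+\bV$ shows that $\En(2\bW^w+\bZ)\le\En(\bY^w+\bZ)$. Combining the two bounds, we obtain \eqref{def:stable}.
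\end{proof}

\begin{theorem}\label{t:flat}
Let $\eta\in(0,1)$, and let $X\in\F_p$ be a random variable with $\En(X)\ge1$. Suppose that one of the following conditions holds.

$1)$ For a sufficiently large $C=C(\eta)$ one has $p\ge C$, and for some $\lambda\in\F_p^*$ of order $t$
\[
\TV(X,\lambda X)\le2^{-\frac12(\log\log p)^4}\,,\qquad\En(X)\le\frac{\min\{\varphi(t),\log p\}}{(\log\log p)^C}\,.
\]

$2)$ For an integer $b\ge2$, $p\nmid b$, the variables $X$ and $bX$ have the same law, and $\En(X)\le c\log p$ with a sufficiently small $c=c(b,\eta)>0$.

Then $\En(X+X')\ge(2-\eta)\En(X)$, where $X'$ is an independent copy of $X$.
\end{theorem}
\begin{proof}
Assume that $\rho(X)\le1-\eta$, and put $H=\En(X)$. We begin with the first case. Let $I=\lceil13\log\log p\rceil+1$. The implied constants below depend only on $\eta$. Define $\gamma>0$ and $\eta'>0$ by
\[
2^{1-2\gamma}=2-\eta/2\,,\qquad 2^{1-\gamma}=2-\eta'\,.
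\]
Put $K=\lceil I^{3C_*}\rceil$, where $C_*=C_*(2,\eta')$, and let $m$ be the least power of two with $m^{\gamma}\ge K$. Thus $K,m\le I^{O(1)}$. We construct four sources, each of entropy between $I^{-O(1)}H$ and $I^{O(1)}H$.

First, apply Lemma \ref{l:long} to $X$ with $\log m$ in place of $I$, with $\delta=\eta/4$ and $s=\lceil32\eta^{-2}\log m\rceil$. Since $(1-3\eta/4)/(1-\eta/4)\le1-\eta/2$, we obtain a source $\bX_1$ such that
\[
\En(\bX_1^{(m)})\le m^{1-2\gamma}\En(\bX_1)\,.
\]

Secondly, put $\bW=\bX_1+2\bX_1+\dots+2^{K-1}\bX_1$. Then
\[
\En(\bW^{(m)})\le K\En(\bX_1^{(m)})\le m^{1-\gamma}\En(\bW)\,.
\]
Hence there is a power of two $m'<m$ such that $\bX_2=\bW^{(m')}$ has $\rho(\bX_2)\le1-\eta'$. By Lemma \ref{l:closure} with $\bV=\bX_1^{(m')}$, the source $\bX_2$ is $\En(\bX_2)/K$--stable with respect to $2$.

Thirdly, Corollary \ref{c:iterate} with $\rho_*=I^{-3}$ gives a source $\bX_3=\bX_2^w$ with $|w|\ll\log I$ and $\rho(\bX_3)\le I^{-3}$.

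Finally, apply Lemma \ref{l:long} to $\bX_3$ with our $I$, $s=I^3$ and $\delta=1/2$. We obtain a source $\bX_4$ whose entropy differs from $\En(\bX_3)$ by a factor of at most $2^6$, and
\begin{equation}\label{f:no_growth}
\En(\bX_4^{(2^I)})\le(1+5/I)^I\En(\bX_4)\le I^{O(1)}H\,.
\end{equation}

Write $\bX_4=(Y,T)$. By the construction, $Y$ is a linear form and $T$ is a tuple of linear forms in $R\le2^{I^3}I^{O(1)}$ independent copies of $X$. Hence the laws of $(Y,T)$ and $(\lambda Y,\lambda T)$ are at distance at most $R\cdot\TV(X,\lambda X)$. Let $Y'$ be a copy of $Y$, conditionally independent of $Y$ given $T$, and let $D=Y-Y'$. For any two laws $P$, $Q$ of a pair $(y,z)$ one has
\[
\sum_zQ(z)\,\|P(\cdot|z)-Q(\cdot|z)\|_1\le2\|P-Q\|_1\,.
\]
So adjoining a conditionally independent copy increases the distance at most three times. For large $p$ it follows that
\[
\TV(D,\lambda D)\le3R\cdot\TV(X,\lambda X)\le(\log p)^{-19}\,.
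\]
Also, $\En(\bX_4)\ge I^{-O(1)}\ge1/\log p$. Now the second part of Lemma \ref{l:K} from the Appendix and \eqref{f:no_growth} give $\min\{\varphi(t),\log p\}\le I^{O(1)}H+5$. This contradicts our assumption if $C$ is large enough.

In the second case $X$ is $0$--stable, and $p$ is large because $c\log p\ge1$. Corollary \ref{c:iterate} with $\rho_*=p^{-4}$ gives a source $\bY$ with $C_*^{-1}H\le\En(\bY)\le C_*H$. By concavity, $\En(\bY^{(p^4)})\le\En(\bY)+p^4d(\bY)\le2C_*H$. The first part of Lemma \ref{l:K} implies $2C_*H\ge\log p-1$, which is impossible for small $c$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:integer}]
We can assume that $|A|\ge2$. Let $X$ and $Y$ be independent and uniformly distributed on $A$ and $B$, so $\TV(X,\lambda X)=1-|A\cap\lambda A|/|A|$. Choose $k$ with $m=2^k\ge\eps^{-2}$, and $\eta$ with $(1-\eta/2)^k\ge1-\eps^2$. A sum of at most $m$ copies of $X$ has entropy in $[1,m\log|A|]$, and its distance from its $\lambda$--dilate is at most $m\cdot\TV(X,\lambda X)$. Hence, if $C$ is large (respectively, $c$ is small), then Theorem \ref{t:flat} applies to all these sums. Using it $k$ times and then using \eqref{f:KV}, we get
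\[
(1-\eps^2)\,m\,\En(X)\le\En(X^{(m)})\le\En(Y+X^{(m)})\le\En(Y)+m\big(\En(X+Y)-\En(Y)\big)\,.
\]
Thus $\En(X+Y)\ge(1-\eps^2)\log(|A||B|)$, and \eqref{f:main} follows. Further,
\[
\E\log r_{A+B}(X+Y)=\log(|A||B|)-\En(X+Y)\le\eps^2\log(|A||B|)\,,
\]
and Markov's inequality gives the last assertion.
\end{proof}

\section{Applications and examples}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{c:shifts}]
Let $\lambda$ be a generator of $\G$ and $t=|\G|$. Since $t\ge\log p$, for large $p$ we have $\varphi(t)/\log t\ge\sqrt{\log p}$. So $A=\G$ satisfies \eqref{cond:main}. It remains to apply Theorem \ref{t:main} with $\eps/2$ in place of $\eps$ and $B=\pm\G$, and to note that $r_{\G-\G}(s)=|\G\cap(\G+s)|$.
\end{proof}

For the second corollary we need Helfgott's theorem \cite{H}, complemented for large sets by \cite{NP}. It states that there is an absolute constant $c>0$ such that any symmetric generating set $S$ of $\SL_2(\F_p)$ containing the identity satisfies either $|S^3|\ge|S|^{1+c}$ or $S^3=\SL_2(\F_p)$.

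\begin{proof}[Proof of Corollary \ref{c:growth}]
Let $X$ be uniformly distributed on $A$. The laws of all the sums $X^{(2^i)}$ are $\G$--invariant. By Theorem \ref{t:flat}, we have $\En(X^{(2^{i+1})})\ge2^{1-\eps}\En(X^{(2^i)})$ as long as $\En(X^{(2^i)})\le\log p/(\log\log p)^C$. Taking the largest power of two not exceeding $k$, we obtain \eqref{f:kA}.

Any $u_a$ with $a\ne0$ generates the group $\mathbf{U}$ of all translations. Since $g\notin\mathbf{B}$, the groups $\mathbf{U}$ and $g\mathbf{U}g^{-1}$ are distinct Sylow $p$--subgroups of $\SL_2(\F_p)$, and hence they generate it. Use \eqref{f:kA} with $\eps/2$ in place of $\eps$. It shows that for some $k\ll(\log p/\log|A|)^{1+\eps}$ the ball $S$ of radius $k$ in our Cayley graph has $\log|S|\ge\log p/(\log\log p)^{O_\eps(1)}$. After $O_\eps(\log\log\log p)$ applications of Helfgott's theorem we reach the whole group. Each application triples the radius, and this gives \eqref{f:diam}.
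\end{proof}

\begin{remark}\label{r:sharp}
The term $\varphi(t)$ in \eqref{cond:main} cannot be omitted. Suppose that $(2t^2)^{\varphi(t)}<p$, and let $\zeta$ be a complex primitive root of unity of order $t$. Consider all elements of $\Z[\zeta]$ whose conjugates do not exceed $t^2$ in absolute value. Taking norms, we see that the homomorphism $\zeta\mapsto\lambda$ is injective on this set. Its image $A$ is $\lambda$--invariant. Counting combinations of the powers of $\zeta$ and comparing volumes, we get
\[
t^{\varphi(t)}\le|A|\le(2t^2+1)^{\varphi(t)}\,,\qquad|A+A|\le5^{\varphi(t)}|A|\le|A|^{1+3/\log t}\,.
\]
Here $\log|A|\ll\varphi(t)\log\log p$.
\end{remark}

\begin{remark}
The exceptional pairs in Theorem \ref{t:main} are unavoidable. The $\G$--invariant set $A=\G\cdot\{1,\dots,N\}$ contains at least $N^3/2\ge|A|^3/(2|\G|^3)$ solutions to $a_1+a_2=a_3+a_4$. This is $|A|^{3-o(1)}$ if $|\G|=N^{o(1)}$. Thus the analogue of Theorem \ref{t:flat} for the $\ell^2$--norm, which is the usual measure of flatness in the Bourgain--Gamburd machine, is false.
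\end{remark}

\section{Appendix}\label{sec:appendix}

Here we prove the lower bound for the entropy of long sums which was used in Section \ref{sec:flat}. The argument is a variant of that of Konyagin \cite{K}. We need the following consequence of Dobrowolski's theorem \cite{D}. There is an absolute constant $c>0$ such that, for $n\ge3$, any non--zero algebraic integer of degree at most $n$ which is not a root of unity has Mahler measure at least $1+c/\log^3n$.

\begin{lemma}\label{l:K}
Let $p$ be a sufficiently large prime, $L=\log p$, and let $\bY=(Y,T)$ be a source with $\En(\bY)\ge1/L$. Put $D=Y-Y'$, where $Y'$ is a copy of $Y$, conditionally independent of $Y$ given $T$.

$1)$ One has $\En(\bY^{(p^4)})\ge L-1$.

$2)$ If $\lambda\in\F_p^*$ has order $t$ and $\TV(D,\lambda D)\le L^{-19}$, then for $N=\lceil L^{13}\rceil$
\[
\En(\bY^{(N)})\ge\min\{\varphi(t),L\}-5\,.
\]
\end{lemma}
\begin{proof}
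Since $\En(D)\ge\En(Y|Y',T)\ge1/L$, Fano's inequality gives $\Pb(D\ne0)\ge L^{-3}$. Let $\|x\|$ be the distance from $x$ to the nearest integer, and put $\psi(\xi)=\E\,e^{2\pi i\xi D/p}$. Then
\[
0\le\psi(\xi)\le1-8\,\E\|\xi D/p\|^2\,.
\]
The mean collision probability of $\bY^{(N)}$ equals $p^{-1}\sum_\xi\psi(\xi)^N$. So for any $N$, by Jensen's inequality,
\begin{equation}\label{f:collision}
2^{-\En(\bY^{(N)})}\le\frac1p\sum_{\xi\in\F_p}\psi(\xi)^N\,.
\end{equation}
For $\xi\ne0$ we have $\psi(\xi)\le1-8L^{-3}p^{-2}$, and the first part follows.

Now let $N=\lceil L^{13}\rceil$, $h=\En(\bY^{(N)})$, and suppose that $h<L-5$. Put $R=\lceil L^5\rceil$,
\[
f(a)=\frac1R\sum_{0\le i<R}\|a\lambda^i/p\|^2\,,\qquad
\Xi=\{a\in\F_p:\ \|a\lambda^i/p\|\le L^{-2}\ \mbox{ for all }0\le i<R\}\,.
\]
Let $z$ have the law of $D$ conditioned on $D\neq0$. By the almost invariance of $D$,
\[
\E\|\xi D/p\|^2\ge\E f(\xi D)-RL^{-19}\ge L^{-3}\,\E f(\xi z)-RL^{-19}\,.
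\]
Hence, by convexity, $\psi(\xi)^N\le2\,\E\exp(-8NL^{-3}f(\xi z))$. If $a\notin\Xi$, then $f(a)\ge L^{-4}/R$ and $\exp(-8NL^{-3}f(a))\le p^{-4}$. Summing over $\xi$ and using \eqref{f:collision}, we obtain
\[
|\Xi|\ge2^{-h-2}p>1\,.
\]

Let $n=\lceil h\rceil+4\le L$. If $y=\sum_{i=0}^n\eps_i\lambda^i$ with $\eps_i\in\{0,1\}$, then $\|ay/p\|\le1/6$ for all $a\in\Xi$, and so $|\sum_{a\in\Xi}e^{2\pi iay/p}|\ge|\Xi|/2$. By Parseval's identity there are at most $4p/|\Xi|<2^{n+1}$ such residues $y$. Thus two of our sums coincide. After dividing by a power of $\lambda$, we find a monic polynomial $P$ of degree at most $n$, with coefficients in $\{0,\pm1\}$, such that $P(0)\ne0$ and $P(\lambda)=0$ in $\F_p$.

Fix a non--zero $a\in\Xi$ and choose integers $x_i\equiv a\lambda^i\pmod p$, $|x_i|\le pL^{-2}$, $0\le i<R$. Let $\mathcal{S}$ be the shift operator on sequences. Whenever the integer $(P(\mathcal{S})x)_i$ is defined, it is divisible by $p$ and is less than $p$ in absolute value. Hence it vanishes, and $x$ extends to an infinite integer sequence with $P(\mathcal{S})x=0$. The minimal polynomial $Q$ of this sequence is a monic divisor of $P$ in $\Z[X]$. Since $aQ(\lambda)\equiv(Q(\mathcal{S})x)_0=0$, some monic irreducible factor $Q_1\in\Z[X]$ of $Q$ vanishes at $\lambda$ modulo $p$.

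For a complex root $\alpha$ of $Q_1$ put $Q_\alpha=Q/(X-\alpha)$. Then $(Q_\alpha(\mathcal{S})x)_i=\beta_\alpha\alpha^i$, where $\beta_\alpha\in\Z[\alpha]$, and $\beta_\alpha\neq0$ by the minimality of $Q$. The product of $\beta_\alpha$ over all roots of $Q_1$ is a non--zero integer. All roots of $P$ have modulus at most $2$, so the sum of the absolute values of the coefficients of $Q_\alpha$ is at most $3^n$. Therefore
\[
|\beta_\alpha\alpha^i|\le3^np\qquad\mbox{for }0\le i\le R-n\,.
\]
Using this bound with $i=0$ for the other roots, we get $|\beta_\alpha|\ge(3^np)^{1-n}$. Consequently $|\alpha|^{R-n}\le(3^np)^n\le2^{O(L^2)}$, that is, $|\alpha|\le1+O(L^{-3})$. So the Mahler measure of $Q_1$ is $1+O(L^{-2})$. By Dobrowolski's theorem $Q_1$ is the cyclotomic polynomial of some order $e$, and $\varphi(e)\le n$. Then $\lambda^e=1$, whence $t$ divides $e$ and $\varphi(t)\le n\le h+5$, as required.
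\end{proof}

\end{document}
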